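\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\bM}{\mathbf{M}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\lct}{lct}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{intrormk}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Approximation by bounded complements]{Approximating log Calabi--Yau pairs by bounded complements}
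\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $\rr$-complement $\Delta$ of a log canonical pair can be replaced by an $n$-complement whose log discrepancy is at most $1+\epsilon$ times that of $\Delta$ at every valuation. The integer $n$ depends only on $\epsilon$, the coefficient set of the pair, and the coregularity of $\Delta$. The dimension is arbitrary, and no Fano type hypothesis is made. As a consequence, every valuation computing the log canonical threshold of a graded sequence of ideals on a complex klt pair is quasi-monomial.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complement of a pair $(X,B)$ is a larger boundary that makes it log Calabi--Yau. Shokurov conjectured that a pair with a complement has one of bounded index, and he developed this theory for surfaces \cite{Sho00}. For contractions of Fano type, Birkar proved the conjecture for hyper-standard coefficients \cite{Bir19}. More general coefficients are treated in \cite{FM20,HLS19,Sho20,CHHX25}, and bounds in terms of the coregularity are studied in \cite{FFMP25}. Without the Fano type hypothesis, Filipazzi, Moraga and Xu settled dimension three, for rational coefficients in a DCC set with rational accumulation points \cite[Theorem 1]{FMX}. Chen, Han and Xue then obtained results for $3$-folds with real coefficients \cite{CHX24}. The main obstacles in higher dimension were abundance and the index conjecture. Both were removed in 2026 \cite{OAIa,OAIb,HJL26,HLS26}.

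These results on complements compare the new boundary with the old one through coefficients on a fixed model. One may first extract divisors of log discrepancy at most one, but the remaining valuations are not seen. In this article, we control all valuations at once. We write $A_\Delta(E)$ for the log discrepancy of a prime divisor $E$ over $X$ with respect to $(X,\Delta)$. The \emph{coregularity} over a point $t$ of the base is the least dimension of a stratum of a dlt model that meets the fiber over $t$. It is at most $\dim X$.

\begin{introthm}\label{main}
Let $c\geq 0$ be an integer, let $\epsilon>0$, and let $\Lambda\subset\qq\cap[0,1]$ be a DCC set with rational accumulation points. There is a positive integer $n=n(c,\Lambda,\epsilon)$ with the following property. Let $X\to T$ be a contraction of normal quasi-projective complex varieties, let $t\in T$ be a closed point, and let $0\leq B\leq\Delta$ be $\rr$-divisors on $X$ such that
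\begin{itemize}
\item the coefficients of $B$ lie in $\Lambda$;
\item $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_\rr 0$ over a neighborhood of $t$; and
\item $(X,\Delta)$ has coregularity at most $c$ over $t$.
\end{itemize}
Then, after shrinking $T$ around $t$, there is $\Gamma\geq B$ such that $(X,\Gamma)$ is log canonical, $n(K_X+\Gamma)\sim 0$, and
\begin{equation}\label{eq:main}
A_\Gamma(E)\leq(1+\epsilon)A_\Delta(E)\qquad\text{for every prime divisor $E$ over $X$.}
\end{equation}
\end{introthm}

Taking $\dim X=c=3$ and forgetting \eqref{eq:main}, we recover \cite[Theorem 1]{FMX} over $\cc$; a non-closed point is handled by passing to a general closed point of its closure. The coefficients of $\Delta$ are arbitrary real numbers. Thus, for $B=0$, the theorem approximates every log Calabi--Yau pair from one side by a pair of bounded index. To our knowledge, \eqref{eq:main} is new even for projective space and for smooth germs, and even with $1+\epsilon$ replaced by a large constant. Its strength is illustrated by the following consequence.

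\begin{introcor}\label{cor:JM}
Let $(X,B)$ be a complex klt pair with rational coefficients, and let $\mathfrak a_\bullet$ be a graded sequence of ideals with $0<\lct(X,B;\mathfrak a_\bullet)<\infty$. Then every valuation that computes $\lct(X,B;\mathfrak a_\bullet)$ is quasi-monomial.
\end{introcor}

For complex varieties, this is the strong version of Conjecture B of Jonsson and Musta\c{t}\u{a} \cite{JM12}. Xu used complements to prove the weak version, that some quasi-monomial valuation computes the threshold \cite{Xu20}.

\begin{intrormk}
Shokurov's notion of b-$n$-complement \cite{Sho20} suggests asking for \eqref{eq:main} with $\epsilon=1/n$ and $n$ in a finite set. We do not prove this, and our $n$ is not explicit. In \S\ref{sec:examples}, we show that $n$ must depend on $\epsilon$ and on $c$, and that no opposite inequality holds. Lower bounds for log discrepancies of complements in the Fano type case are the subject of \cite{OAIc}.
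\end{intrormk}

\begin{intrormk}
Two results from 2026 preprints enter the proof: the existence of good minimal models and the boundedness of pluricanonical characters. They are stated as Theorems \ref{thm:gmm} and \ref{thm:char}.
\end{intrormk}

\section{Sketch of the proof}

\subsection{Extremal complements}
We may replace $\Delta$ a bounded number of times by complements that satisfy \eqref{eq:main} for a smaller $\epsilon$. So we may assume that no such replacement lowers the coregularity. Let $W$ be a minimal stratum. Then any candidate for $\Gamma$ that agrees with $\Delta$ at the generic point of $W$ is automatically log canonical (\S\ref{sec:extremal}). This is a valuative form of the division into exceptional and non-exceptional pairs in \cite{Sho00,Bir19}.

\subsection{The auxiliary boundary}
On a log resolution $Y$, the conditions $\Gamma\geq B$ and \eqref{eq:main} become $\Gamma_Y\geq B^-$ for a divisor $B^-$ that may have very negative coefficients. The main observation is that $-(K_Y+B^-)\sim_\rr\epsilon(K_Y+\Sigma)$ for a log smooth \emph{boundary} $\Sigma$. Moreover, along each prime divisor, either $\Sigma$ has coefficient one or $B^-$ agrees with $B$. So the MMP and the ACC theorems apply.

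\subsection{Constructing and lifting the complement}
Let $V$ be the image of $W$ in the ample model of $K_Y+\Sigma$. It carries a generalized pair with moduli part of bounded index (\S\ref{sec:adj}), and the alternative above descends to $V$. On a Fano type model of $V$, extremality bounds the log discrepancies from below, and Birkar's theorems produce a complement (\S\ref{sec:fano}). We extend it to a $\qq$-complement on $X$. That extension supplies the multiplier ideal needed to lift it in bounded degree (\S\ref{sec:lift}). This settles finite coefficient sets. The reduction to them is in \S\ref{sec:dcc}.

\section{Preliminaries}

We work over $\cc$. We follow \cite{Kol13} for pairs and \cite{BZ16} for generalized pairs. The generic point of a variety $W$ is denoted by $\xi_W$.

\subsection{Complements and forms}
Given a contraction $X\to T$ and a closed point $t$, we take $T$ affine and shrink it freely around $t$. ``The fiber'' is the fiber over $t$. An \emph{$\rr$-complement} of a boundary $B$ is a divisor $\Delta\geq B$ with $(X,\Delta)$ lc and $K_X+\Delta\sim_\rr0$. It is a \emph{$\qq$-complement} if it is rational, and an \emph{$n$-complement} if $n(K_X+\Delta)\sim0$. We write $\Delta_Y$ for the crepant transform on a birational model $Y$. An inequality $A_\Theta\leq\lambda A_\Delta$ refers to all prime divisors over $X$.

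A \emph{$q$-form} is a nonzero rational $q$-canonical form. Thus $q(K_X+B)\sim0$ if and only if $\ddiv\theta=-qB$ for some $q$-form $\theta$. We also write $\ddiv\varphi$ for $\varphi\in\cc(X)^*\otimes\qq$.

We often use the following fact. An effective divisor that is $\rr$-linearly trivial over the base of a contraction is the pull-back of an effective divisor.

\subsection{Quoted theorems}

\begin{theorem}[{\cite[Theorem 11.1]{OAIa}, \cite[Theorem 1.1]{HJL26}}]\label{thm:gmm}
Let $(X,\S)$ be an lc pair with real coefficients, projective over a quasi-projective variety $T$. If its log canonical divisor is pseudo-effective over $T$, then it has a good minimal model over $T$.
\end{theorem}

For a $\qq$-factorial dlt pair, an MMP with ample scaling reaches such a model \cite[Theorem 4.1]{Bir12}. Suppose that $X\dashrightarrow X'$ is an MMP for an effective divisor $F$. Then $X\setminus\Supp F$ is an open subset of $X'\setminus\Supp F'$ whose complement has codimension at least two, and $\ord_EF'\leq\ord_EF$ for all $E$.

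\begin{theorem}[{\cite[Theorem 6.1]{OAIb}, \cite[Corollary 1.5]{HLS26}}]\label{thm:char}
Given $c$ and $q$, there is a positive integer $\ell(c,q)$ with the following property. Let $(W,B_W)$ be a projective klt pair of dimension at most $c$ with $q(K_W+B_W)\sim0$. Then every crepant birational self-map acts on $H^0(W,q(K_W+B_W))$ by an $\ell(c,q)$-th root of unity.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.8]{Bir21}, \cite[Theorem 1.1]{Bir23}}]\label{thm:birkar}
Let $(V,C)$ be a projective $\qq$-factorial $\eta$-lc pair of dimension $d$, where $\eta>0$.
\begin{enumerate}
\item If $-(K_V+C)$ is nef and big, then $V$ has a very ample divisor whose degree is bounded in terms of $d$ and $\eta$.
\item Let $H$ be very ample with $H^d\leq r$, let $N\geq0$, and assume that $H-C$ and $H-N$ are pseudo-effective. Then $(V,C+\rho N)$ is lc for some $\rho=\rho(d,r,\eta)>0$.
\item If $N$ is integral, nef and big, and $N-K_V$ is pseudo-effective, then $|mN|$ is birational for some $m=m(d,\eta)$.
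\end{enumerate}
\end{theorem}

We use the hyper-standard sets
\[
\Phi_q=\{1-j/(ql)\mid j,l\in\zz,\ 0\leq j\leq q,\ l\geq1\}.
\]
Each $\Phi_q$ is preserved by divisorial adjunction for dlt pairs. Indeed, a coefficient of the different that is less than one has the form $1-(1-\sum k_ib_i)/m$. Elements of $\Phi_q\setminus\frac1q\zz$ are at least $\frac12$, so at most one of them occurs in the sum, counted with multiplicity.

The next statement follows at once from the ACC for generalized lc thresholds and the global ACC.

\begin{theorem}[{\cite[Theorems 1.5 and 1.6]{BZ16}}]\label{thm:bz}
Given $c$ and $p$, there is $\eta_1\in(0,1)$ with the following property. Let $(V,\Xi+xS,\bM)$ be a projective generalized lc pair of dimension at most $c$. Assume that $p\bM$ is b-Cartier, $\Xi$ has coefficients in $\Phi_p$, $S\neq0$ is reduced and shares no component with $\Xi$, and $1-\eta_1<x<1$. Then $K_V+\Xi+xS+\bM_V\not\equiv0$. If $S$ is $\qq$-Cartier, then $(V,\Xi+S,\bM)$ is generalized lc.
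\end{theorem}

\subsection{Strata}
The \emph{strata} of a dlt pair, or of a log smooth sub-lc sub-pair, $(X,B)$ are its lc centers and $X$ itself. A stratum $W$ carries the different $B_W$. Let $\theta$ be a $q$-form, with $q$ even, such that $\ddiv\theta+qB$ vanishes near $\xi_W$. Then $\theta$ has a residue $\theta_W$, which is a $q$-form on $W$, and
\[
\ddiv\theta_W+qB_W=(\ddiv\theta+qB)|_W.
\]
Unless we ask for specific divisors to be extracted, dlt modifications are taken to be isomorphisms over the log smooth locus.

\begin{lemma}[Koll\'ar]\label{lem:source}
Let $(X_1,B_1)$ and $(X_2,B_2)$ be dlt pairs with contractions to $Z$. Assume that they are crepant birational over $Z$ and that $K_{X_i}+B_i\sim_{\rr,Z}0$. Let $z\in Z$, and let $W_i\subset X_i$ be minimal among the strata meeting the fiber over $z$. Then $W_1$ and $W_2$ are birational over $Z$. If $\ddiv\theta=-qB_1$ over a neighborhood of $z$, with $q$ even, then the birational map can be chosen to identify the residues of $\theta$.
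\end{lemma}

\begin{proof}
A small perturbation makes the coefficients rational without changing the strata. For $X_1=X_2$, the statement is \cite[Theorem 4.40]{Kol13} and \cite[Proposition 14]{Kol16}.

In general, assume that $\dim W_1\leq\dim W_2$, and take a monomial valuation with rationally independent weights at $\xi_{W_1}$. Its log discrepancy is zero, so it is also monomial at the generic point of a stratum of $X_2$. Comparing rational ranks, that stratum has dimension at most $\dim W_1$. So it is minimal, and we may take it as $W_2$. The residue field of the valuation is $\cc(W_1)=\cc(W_2)$. The two systems of monomial coordinates differ by units of the valuation ring and a unimodular matrix, so residues of even degree agree.
\end{proof}

In particular, the coregularity is well defined. It can also be computed from the strata of a log resolution. Hence, if $\Theta$ and $\Delta$ are $\rr$-complements with $A_\Theta\leq\lambda A_\Delta$, the coregularity of $\Theta$ is at most that of $\Delta$.

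\begin{lemma}\label{lem:center}
Let $(X,B)$ be a dlt pair with rational coefficients, and let $g\colon X\to Z$ be a contraction with $-(K_X+B)\sim_\qq g^*H$. Let $W$ be a stratum that contains no smaller stratum. Then $V=g(W)$ is normal. Suppose further that $H$ is ample for a contraction $Z\to T$ and that $W$ meets the fiber over $t$. Then $V\subset g(W')$ for every stratum $W'$ meeting that fiber.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:source}, we have $V\subset g(W')$ as soon as these two sets meet. The variety $Z$ is a quasi-log canonical pair with quasi-log canonical class $-H$, and its strata are the images of those of $(X,B)$. Thus $V$ is a minimal stratum, hence normal. For the second claim, vanishing for the ideal of $V\cup g(W')$ shows that $\oo(T)\to\oo(V\cup g(W'))$ is surjective. So this union has connected fiber over $t$, and $V$ meets $g(W')$. Both facts on quasi-log varieties are in \cite{Amb03} and \cite[\S6.3]{Fuj17}.
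\end{proof}

\subsection{The auxiliary boundary}\label{sec:aux}
Fix a rational number $\epsilon>0$. Let $(X,\Delta)$ be lc with $K_X+\Delta\sim_\rr0$, let $B$ be a boundary supported on $\Supp\Delta$, and let $Y\to X$ be a log resolution of $(X,\Delta)$. For a prime divisor on $Y$, let $\delta$ be its coefficient in $\Delta_Y$, and let $b$ be its coefficient in $B$ if it is not exceptional. Define $B^-$ on $Y$ to have coefficient
\[
\begin{cases}
\delta-\epsilon(1-\delta)&\text{along exceptional divisors,}\\
\max\{b,\ \delta-\epsilon(1-\delta)\}&\text{along the others.}
\end{cases}
\]
Define $\Sigma_B$ by
\begin{equation}\label{eq:sigma}
(1+\epsilon)\Delta_Y=B^-+\epsilon\Sigma_B.
\end{equation}
Along each prime divisor of $Y$, one of the following holds:
\begin{itemize}
\item[(S1)] $\Sigma_B$ has coefficient $1$; or
\item[(S2)] the divisor is not exceptional, $B^-$ has coefficient $b$, and $\Sigma_B$ has coefficient $\delta+(\delta-b)/\epsilon<1$.
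\end{itemize}
Since $(Y,\Sigma_B)$ is sub-lc, \eqref{eq:sigma} gives $A_{B^-}\leq(1+\epsilon)A_\Delta$. Therefore, if $0\leq G\sim_\rr K_Y+\Sigma_B$, then the push-forward $\Theta$ of $B^-+\epsilon G$ to $X$ satisfies
\begin{equation}\label{eq:member}
\Theta\geq B,\qquad K_X+\Theta\sim_\rr0,\qquad A_\Theta\leq(1+\epsilon)A_\Delta.
\end{equation}
If $B\leq\Delta$, then $\Sigma_B$ is a boundary and $\Sigma_B\geq\Delta_Y$. All of this holds for generalized pairs, if the nef part descends to $Y$ and is added to the canonical divisors.

\section{Examples}\label{sec:examples}

The conditions on $\Lambda$ are discussed in \cite[\S4]{FMX}. Here we examine the other features of Theorem \ref{main}.

\begin{example}
We must have $n\geq1/\epsilon$. Let $k=\lceil1/\epsilon\rceil$, and let $\Delta$ be the sum of $2k$ points of $\pp^1$ with coefficient $1/k$. Inequality \eqref{eq:main} forces each point to appear in $\Gamma$, so $2k/n\leq2$.

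The dependence on $c$ is also necessary. The sum $B$ of $c+2$ general hyperplanes in $\pp^c$, with the standard coefficient $1-\frac1{c+2}$, is its own only complement. It has index $c+2$.
\end{example}

\begin{example}
The usual rounding inequality does not imply \eqref{eq:main}. Let $k$ be a large multiple of $10$. Let $\Delta$ be the sum of $3k$ lines in $\pp^2$ with coefficient $1/k$, such that $9k/10$ of the lines pass through a point $x$ and they are otherwise general. The pair is terminal, so there is nothing to extract. If $n+1<k$, a general cubic $\Gamma$ satisfies $n\Gamma\geq\lfloor(n+1)\Delta\rfloor=0$. However, the blow-up of $x$ has $A_\Gamma=2$ and $A_\Delta=11/10$.
\end{example}

\begin{example}
We cannot ask for $A_\Gamma\geq\lambda A_\Delta$ with $\lambda>0$. Let $X$ be a Halphen surface with a multiple fiber $mF$, where $F$ is smooth and $m>n$. A general fiber with coefficient $1/m$ is a klt $\qq$-complement. The only $n$-complement is $F$.
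\end{example}

\section{Extremal complements}\label{sec:extremal}

In this section, we reduce to a situation in which log canonicity is automatic.

\begin{definition}
Let $\lambda>1$. An $\rr$-complement $\Delta$ of $B$ is \emph{$\lambda$-extremal} if no $\rr$-complement $\Theta$ of $B$ with $A_\Theta\leq\lambda A_\Delta$ has smaller coregularity.
\end{definition}

\begin{lemma}\label{lem:extremal}
Let $B$ be rational, and let $\Delta$ be an $\rr$-complement of $B$ of coregularity at most $c$. Then $B$ has a $\lambda$-extremal $\qq$-complement $\Delta'$ with $A_{\Delta'}\leq\lambda^{2c+1}A_\Delta$.
\end{lemma}

\begin{proof}
Over a fixed neighborhood of $t$, the $\rr$-complements of $B$ supported on $\Supp\Delta$ form a rational polytope. Let $\Delta'$ be a rational point of the smallest face containing $\Delta$. If $\Delta'$ is close to $\Delta$, then $(\lambda\Delta-\Delta')/(\lambda-1)$ lies in the same face. So it is lc, which means that $A_{\Delta'}\leq\lambda A_\Delta$. If $\Delta'$ is not $\lambda$-extremal, we lower the coregularity at the cost of a factor $\lambda$ and start again. This happens at most $c$ times.
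\end{proof}

\begin{notation}
Let $\Delta$ be an $\rr$-complement of $B$. We say that $B\leq\Delta$ is in \emph{standard position} if $(X,\Delta)$ is $\qq$-factorial dlt, $\lfloor B\rfloor=\lfloor\Delta\rfloor$, and every stratum meets the fiber. We then fix a minimal stratum $W$, so that $\dim W$ is the coregularity.

We can always reach standard position: take a dlt modification, raise the coefficients of the strict transform of $B$ to one along $\lfloor\Delta\rfloor$, and shrink $T$. Complements of the new boundary push forward to complements of the old one with the same log discrepancies. In particular, extremality is preserved.
\end{notation}

\begin{lemma}\label{lem:rigid}
Let $B\leq\Delta$ be in standard position. Let $\Theta\geq B$ satisfy $K_X+\Theta\sim_\rr0$ and $\Theta=\Delta$ near $\xi_W$. Assume that no $\rr$-complement on the segment from $\Delta$ to $\Theta$ has coregularity less than $\dim W$. Then, near the fiber, $(X,\Theta)$ is lc and $(W,\Theta_W)$ is klt.

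The assumption holds if $\Delta$ is $\lambda$-extremal and $A_\Theta\leq\lambda A_\Delta$.
\end{lemma}

\begin{proof}
Put $J=\Theta-\Delta\sim_\rr0$. Let $u\in[0,1]$ be maximal such that $\Delta+uJ$ is lc near the fiber, and suppose that $u<1$. Then $\Delta+uJ$ has an lc place $E$ with $\ord_EJ>0$ whose center meets the fiber.

Let $(X',S+D)$ be a $\qq$-factorial dlt modification of $(X,\Delta+uJ)$, with reduced part $S$ and fractional part $D$. If $u=0$, take $X'=X$. Let $J'$ be the pull-back of $J$. Its coefficients along $S$ are non-negative. For $u=0$, this holds because $\Theta\geq\lfloor\Delta\rfloor$. For $u>0$, it holds because $u\ord_{S_i}J=A_\Delta(S_i)$ for each component $S_i$. Since $\Theta\geq0$ and $u<1$, the negative part of $J'$ is then supported on $D$. Hence $J'+kD\geq0$ for $k\gg0$.

For small $\tau>0$, we run an MMP for $K_{X'}+S+(1+\tau)D\sim_\rr\tau D$. It is an isomorphism at the generic point of each stratum, and it creates no new strata. On the final model, $-(K+S)\sim_\rr D$ is semi-ample and defines a contraction $g$ over $T$. By assumption, the transform of $W$ is a minimal stratum. The transform of $J'+kD$ is a pull-back via $g$ and does not contain $W$. By Lemma \ref{lem:center}, it contains no stratum meeting the fiber. This contradicts $\ord_EJ>0$.

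Thus $\Theta$ is lc. The transform of $W$ is a minimal stratum of a dlt modification of $(X,\Theta)$, so $(W,\Theta_W)$ is klt near the fiber.
\end{proof}

\section{Effective adjunction to a minimal center}\label{sec:adj}

In this section, we bound indices in terms of the dimension of a stratum. Residues and characters are used in this way in \cite{FMM25,FFMP25}, and \cite[Theorem 1.6]{HLS26} bounds moduli denominators of contractions through inertia characters. We need a version for a map from a stratum whose fibers may be disconnected. Throughout, $q$ is even.

\begin{lemma}\label{lem:char}
Let $(X,B)$ be lc, let $g\colon X\to Z$ be a contraction, and let $\theta$ be a $q$-form with $\ddiv\theta=-qB$. Let $\sigma$ be an automorphism of $Z$ of finite order. Let $\tau$ be a birational self-map of $X$ over $\sigma$ with $\tau^*\theta=\zeta\theta$, where $\zeta\in\cc^*$. Assume that a dlt modification has a stratum of dimension at most $c$ whose image $V$ is fixed pointwise by $\sigma$. Then $\zeta^{\ell(c,q)}=1$.
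\end{lemma}

\begin{proof}
We may assume that $(X,B)$ is dlt and $Z$ is affine. Take general affine linear functions $h_1,\dots,h_{\dim V}$ on $Z/\langle\sigma\rangle$. Replace $B$ by $B+\sum g^*\ddiv h_i$ and $\theta$ by $\theta/\prod h_i^q$. Now some stratum of dimension at most $c$ lies over a closed point $z$ fixed by $\sigma$. Let $W$ be a minimal stratum inside it. Then $(W,B_W)$ is projective and klt, and $\ddiv\theta_W=-qB_W$.

Apply Lemma \ref{lem:source} to the crepant map $\tau$, where the target maps to $Z$ by $\sigma^{-1}\circ g$. We obtain a birational self-map of $W$ that multiplies $\theta_W$ by $\zeta$. It is crepant, so Theorem \ref{thm:char} applies.
\end{proof}

\begin{lemma}\label{lem:index}
Let $(X,B)$ be dlt with $qB$ integral, and let $g\colon X\to Z$ be a contraction with $K_X+B\sim_{\qq,Z}0$. Let $W$ be a stratum of dimension at most $c$, and set $V=g(W)$. Then $q\ell(c,q)(K_X+B)\sim0$ over a neighborhood of $\xi_V$.
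\end{lemma}

\begin{proof}
Write $K_X=\ddiv\omega$ and $D=q(K_X+B)$. Let $m$ be minimal such that $mD\sim0$ over some open set meeting $V$. Shrink $Z$ so that it is affine and $mD=\ddiv\varphi$. By minimality, $\cc(X)(y)$ with $y^m=\varphi$ is a field. The normalization $\pi\colon X'\to X$ in this field is \'etale over the smooth locus. So $(X',\pi^*B)$ is lc, and $W$ lifts to a stratum of a dlt modification. The form $y^{-1}\pi^*\omega^q$ has divisor $-q\pi^*B$. A generator $\gamma$ of the Galois group multiplies it by a primitive $m$-th root of unity.

Let $X'\to Z'\to Z$ be the Stein factorization. Suppose that $k>1$ points of $Z'$ lie over a closed point $z\in V$. They are permuted cyclically by $\gamma$. By interpolation and averaging, there is a function $h$ on $Z'$ that vanishes at none of them and has the same character as $y^{m/k}$. Then $y^{m/k}/h\in\cc(X)$ has divisor $\frac mkD$ over a neighborhood of $z$, contradicting minimality. So $\gamma$ fixes the preimage of $V$ pointwise, and $m\mid\ell(c,q)$ by Lemma \ref{lem:char}.
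\end{proof}

Suppose that $W$ dominates $V$, and let $E$ and $P$ be prime divisors over $W$ and $V$. We write $E\to P$ if $\ord_E|_{\cc(V)}=m_E\ord_P$ for an integer $m_E>0$.

\begin{proposition}\label{prop:adj}
In the situation of Lemma \ref{lem:index}, assume that $W$ is projective and contains no smaller stratum. There is a multiple $p=p(c,q)$ of $q$ such that the following hold.
\begin{enumerate}
\item There is a $p$-form $\theta$ with $\ddiv\theta+pB=p\,g^*L$, where $L$ is a $\qq$-Cartier $\qq$-divisor and $V\not\subset\Supp L$.
\item There is a generalized klt pair $(V,B_V,\bM)$ with $p\bM$ b-Cartier and $K_V+B_V+\bM_V=L|_V$. Its log discrepancies are
\[
A_{B_V}(P)=\min_{E\to P}A_{B_W}(E)/m_E.
\]
\item If $E\to P$, then $d(E):=A_{B_W}(E)-m_EA_{B_V}(P)$ lies in $\frac1p\zz_{\geq0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $n_0=q\ell(c,q)$. Lemma \ref{lem:index} gives an $n_0$-form $\theta$ such that $\ddiv\theta+n_0B$ vanishes over a neighborhood of $\xi_V$. This divisor is $\qq$-trivial over $Z$, so it equals $n_0g^*L$ with $L$ as in (1). We set $p=n_0\ell(c,n_0)$, and at the end we replace $\theta$ by $\theta^{p/n_0}$. The variety $V$ is normal by Lemma \ref{lem:center}.

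\textbf{Step 1:} We lift Galois automorphisms, following \cite{Kol16}.

Let $K=\cc(V)$, and let $\tilde K$ be its algebraic closure in $\cc(W)$. Let $K_1\supset\tilde K$ be any finite Galois extension of $K$, and put $\mathbb F=\cc(W)\otimes_{\tilde K}K_1$. Choose an \'etale morphism $Z_1\to Z$ such that the preimage of $V$ is irreducible with function field $K_1$. The components of the preimage of $W$ in $X\times_ZZ_1$ are minimal strata. Their function fields are $\cc(W)\otimes_{\tilde K,\iota}K_1$, where $\iota$ runs over the $K$-embeddings $\tilde K\to K_1$. By Lemma \ref{lem:source}, any two of them are isomorphic over $K_1$, compatibly with $\theta_W$. Let $\sigma\in\mathrm{Gal}(K_1/K)$. Composing $1\otimes\sigma$ with such an isomorphism, we extend $\sigma$ to an automorphism of $\mathbb F$ that fixes $\theta_W$.

\textbf{Step 2:} We construct the generalized pair.

Define a b-divisor $\mathbf B$ by the formula for log discrepancies in (2), and put $\bM=\overline{L|_V}-\mathbf K-\mathbf B$. Let $W_1$ and $V_1$ be the normalizations of $W$ in $\mathbb F$ and of $V$ in $K_1$. Let $B_1$ be the crepant pull-back of $B_W$ to $W_1$. Then $(W_1,B_1)\to V_1$ is a klt-trivial fibration, and $B_1$ is effective over $\xi_{V_1}$. Its moduli b-divisor descends to a nef divisor on some model \cite[Theorem 0.2]{Amb04}.

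On every model, $B_1$ is the pull-back of $L|_V$ minus $\frac1{n_0}\ddiv\theta_W$. So the automorphisms of Step 1 are crepant, and the discriminant b-divisor on $V_1$ is Galois invariant. By the Hurwitz formula, the moduli b-divisor on $V_1$ is therefore the pull-back of $\bM$. Taking the quotient of an equivariant model and resolving it, we see that $\bM$ descends to a nef $\qq$-divisor on a smooth model of $V$. Since $(W,B_W)$ is a klt pair, $B_V$ is effective and all the numbers $A_{B_V}(P)$ are positive.

\textbf{Step 3:} We bound the denominators.

Let $P$ be a prime divisor on a smooth model $V'$ of $V$, with local equation $x$. Put $\alpha=A_{B_V}(P)+\ord_P(L|_V)$, and let $N$ be the denominator of $n_0\alpha$. Choose $K_1$ containing $x^{1/N}$. Let $P_1$ be a divisor over $P$ on the normalization $V'_1$ of $V'$ in $K_1$, and let $\sigma$ generate its inertia group. The extension of $\sigma$ to $\mathbb F$ multiplies $\theta'=x^{-n_0\alpha}\theta_W$ by a primitive $N$-th root of unity.

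Let $Y\to V_1'$ be a smooth model of $\mathbb F$ on which $\Omega=-\frac1{n_0}\ddiv\theta'$ and the preimage of $P_1$ have simple normal crossings. Over $\xi_{P_1}$, the divisor $\Omega$ is the crepant transform of $B_1$ plus $A_{B_V}(P)\ddiv x$. Hence, after shrinking around $\xi_{P_1}$, it is sub-lc and has a component $S$ of coefficient one that dominates $P_1$.

Write $\Omega=\Omega^+-\Omega^-$ for its positive and negative parts. Run an MMP for $K_Y+\Omega^+\sim_\qq\Omega^-$ over the base. It does not contract $S$. On the generic fiber, $\Omega^-$ is exceptional over $W_1$. So, on the good minimal model and after further shrinking, $\Omega^-$ is a pull-back from the base. It does not contain $S$, so it vanishes over a neighborhood of $\xi_{P_1}$, which we may take $\sigma$-invariant. There $\theta'$ defines a dlt pair of dimension at most $c$, and $\sigma$ fixes the image $P_1$ of $S$ pointwise. Lemma \ref{lem:char} gives $N\mid\ell(c,n_0)$, that is, $p\alpha\in\zz$.

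The coefficient of $\bM$ along $P$ is congruent to $\alpha$ modulo $\zz$. This completes (2). Finally, $d(E)+m_E\alpha$ is the log discrepancy of $E$ for $-\frac1{n_0}\ddiv\theta_W$, so it lies in $\frac1{n_0}\zz$. This gives (3).
\end{proof}

\section{Generalized pairs of Fano type}\label{sec:fano}

In this section, we prove the alternative that will be applied to the minimal center. Step 1 adapts to the auxiliary boundary the ACC argument that bounds the singularities of exceptional pairs in \cite{Bir19}.

\begin{proposition}\label{prop:fano}
Given $c$, $p$ and a rational number $\epsilon>0$, there is a positive integer $n$ with the following property. Let $(V,\Delta,\bM)$ be a projective $\qq$-factorial generalized klt pair of dimension $d\leq c$, with $p\bM$ b-Cartier and $K_V+\Delta+\bM_V\sim_\qq0$. Let $B\leq\Delta$ have coefficients in $\Phi_p$, and assume that $\Delta-B$ is big. Then there is $\Theta\sim_\qq\Delta$ with $\Theta\geq B$ and $A_\Theta\leq(1+\epsilon)A_\Delta$ such that either
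\begin{enumerate}
\item $(V,\Theta,\bM)$ is not generalized klt; or
\item $n(K_V+\Theta+\bM_V)\sim0$.
\end{enumerate}
\end{proposition}

\begin{proof}
All log discrepancies of pairs with nef part $\bM$ are generalized ones. Let $\eta_1$ be as in Theorem \ref{thm:bz}, and put $\eta=\eta_1/(1+1/\epsilon)$.

\textbf{Step 1:} We show that (1) holds if $A_\Delta(S)<\eta$ for some divisor $S$ over $V$.

Let $Y$ be a log resolution that contains $S$ and to which $\bM$ descends. Form $B^-$ and $\Sigma_B$ as in \S\ref{sec:aux}. Let $B^*$ be obtained from $B^-$ by raising the coefficient of $S$ to one, and define $\Sigma^*$ by $(1+\epsilon)\Delta_Y=B^*+\epsilon\Sigma^*$. Then $\Sigma^*$ agrees with $\Sigma_B$ except along $S$, where its coefficient is
\[
x_0=1-(1+1/\epsilon)A_\Delta(S)\in(1-\eta_1,1).
\]
Let $\Xi$ have coefficient $0$ along $S$, coefficient $1$ along the other divisors of type (S1), and coefficient $b$ along the other divisors of type (S2). Then $\Xi$ has coefficients in $\Phi_p$, and
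\[
\Xi+x_0S\leq\Sigma^*,\qquad B^*\leq\Xi+S,
\]
\[
K_Y+B^*+\bM_Y\sim_\qq-\epsilon(K_Y+\Sigma^*+\bM_Y).
\]

Suppose that $K_Y+\Sigma^*+\bM_Y$ is not pseudo-effective. Then an MMP for it ends with a Mori fiber space \cite[Lemma 4.4]{BZ16}, on which effective divisors are relatively nef. On this model, $K+\Xi+x_0S+\bM$ is generalized lc and relatively anti-ample, while $K+\Xi+S+\bM$ is relatively ample. So $S$ is horizontal, and $K+\Xi+xS+\bM$ is relatively numerically trivial for some $x\in(x_0,1)$. By the second assertion of Theorem \ref{thm:bz}, this generalized pair is lc. Its restriction to a general fiber contradicts the first assertion.

So $K_Y+\Sigma^*+\bM_Y$ is pseudo-effective. For rational $u<1$ close to one, $\Sigma_u=(1-u)\Delta_Y+u\Sigma^*$ is a klt boundary. It is big, as its support contains that of the pull-back of $\Delta-B$. Hence $\Sigma_u+\bM_Y$ is $\qq$-linearly equivalent to a big klt boundary. Also $K_Y+\Sigma_u+\bM_Y\sim_\qq u(K_Y+\Sigma^*+\bM_Y)$. By non-vanishing \cite{BCHM}, there is $0\leq G\sim_\qq K_Y+\Sigma^*+\bM_Y$. Since $B^*+\epsilon G\geq B^-$, its push-forward $\Theta$ satisfies the required inequalities, and $A_\Theta(S)\leq0$.

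\textbf{Step 2:} We assume that $A_\Delta\geq\eta$, and we compare $\Delta$ with $B$.

Now the coefficients of $B$ lie in the finite set $\Phi_p\cap[0,1-\eta]$. So $p'B$ is integral for a bounded multiple $p'$ of $p$. As $\Delta$ is big, $V$ is of Fano type. Let $V'$ be the outcome of an MMP for $\Delta-B$, and put $N=\Delta'-B'$. It is effective, nef and big, and $N\sim_\qq-(K_{V'}+B'+\bM_{V'})$. We have $A_{B'}(P)=A_\Delta(P)+\ord_PN$ for all $P$, and therefore
\begin{equation}\label{eq:onV}
A_\Delta(P)\leq A_{B'}(P)\leq1-\mult_PB\quad\text{for every prime divisor $P$ on $V$.}
\end{equation}

On a high resolution, $\bM+\frac12N$ is nef and big. So it is the sum of an ample divisor and an arbitrarily small multiple of a fixed effective one. This gives $0\leq M'\sim_\qq\bM_{V'}+\frac12N$ such that the ordinary pair $(V',\Delta'+M')$ is $\frac\eta2$-lc, with log discrepancies at most $A_\Delta$. Since $-(K_{V'}+B'+M')\sim_\qq\frac12N$, Theorem \ref{thm:birkar}(1) gives a very ample divisor $H$ of bounded degree. Replacing $H$ by $2(d+1)H$, we may assume that $H+2K_{V'}$ is pseudo-effective. The divisor $-K_{V'}-N$ is pseudo-effective, hence so are $H-(\Delta'+M')$ and $H-N$. By Theorem \ref{thm:birkar}(2), there is a uniform $\rho>0$ with $\rho\ord_PN\leq A_\Delta(P)$ for all $P$. Thus
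\begin{equation}\label{eq:rho}
A_{B'}\leq(1+1/\rho)A_\Delta.
\end{equation}

\textbf{Step 3:} We produce a section.

By Theorem \ref{thm:birkar}(3), there is a bounded integer $m$ with the following property. On a high resolution $\pi\colon Y\to V'$, we have $m\pi^*N\sim_\qq Q+R$, with $Q$ a free and big Cartier divisor and $R\geq0$. Write $\Delta_Y$ and $B'_Y$ for the crepant transforms. We may assume that $\bM$ descends to $Y$ and that $\Delta_Y$, $B'_Y$ and $R$ lie in one simple normal crossing divisor.

Put $k=(d+1)m+1$. Let $n$ be a fixed multiple of $p'$ with $n\geq k$ and $n\epsilon\geq1+k/\rho$. Set
\[
\Omega=(n+1-k)\Delta_Y+kB'_Y,\qquad D=-(n+1)K_Y-n\bM_Y-\Omega.
\]
Then $D\sim_\qq k\pi^*N+\bM_Y$, so $D_0=D-(d+1)(Q+R)$ is nef and big. By Kawamata--Viehweg vanishing, $h^0(K_Y+\lceil D_0\rceil+jQ)$ is a polynomial of degree $d$ in $j\geq0$. It is nonzero for some $j\leq d+1$. Hence $K_Y+\lceil D\rceil$ has a nonzero section.

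In other words, there is $\Theta_Y$ with $n(K_Y+\Theta_Y+\bM_Y)\sim0$ and $n\Theta_Y\geq\lfloor\Omega\rfloor$. Since $\Omega-n\Theta_Y\leq\{\Omega\}$ is sub-klt, we get
\[
nA_\Theta<(n+1-k)A_\Delta+kA_{B'}.
\]
By \eqref{eq:rho}, this gives $A_\Theta\leq(1+\epsilon)A_\Delta$. Let $P$ be a prime divisor on $V$ with coefficient $b$ in $B$. By \eqref{eq:onV}, we have $nA_\Theta(P)<n(1-b)+1$. Both $nA_\Theta(P)$ and $nb$ are integers, so $A_\Theta(P)\leq1-b$. Hence the trace $\Theta$ on $V$ satisfies $\Theta\geq B$, and (2) holds.
\end{proof}

\section{Lifting complements from a minimal stratum}\label{sec:lift}

In this section, we prove the main theorem for extremal complements and finite coefficient sets. The next lemma lifts directly from a stratum of any codimension, so that no gluing is needed.

\begin{lemma}\label{lem:lift}
Let $h\colon Y\to Z$ and $Z\to T$ be contractions, with $T$ affine. Let $(Y,\Psi)$ be a log smooth sub-lc sub-pair with $-(K_Y+\Psi)\sim_\qq h^*H$ and $H$ ample. Let $W$ be a stratum that contains no smaller one, and assume that $V=h(W)$ lies in the image of every stratum. Let $\omega$ be an $n$-form, with $n$ even, such that $\ddiv\omega=-n\Psi$ over a neighborhood of $\xi_V$. Assume that all coefficients of $(n+1)\Psi_W+\ddiv\omega_W$ are less than one.

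Then there is a divisor $\Gamma$ with $n(K_Y+\Gamma)\sim0$, with $\Gamma=\Psi$ near $\xi_W$, and with
\[
nA_\Gamma(E)\leq(n+1)A_\Psi(E)
\]
for all $E$. The inequality is strict if $A_\Psi(E)>0$.
\end{lemma}

\begin{proof}
Write $\Psi=S+C$, where $S=\Psi^{=1}$, and put
\[
L=-n(K_Y+S)-\lfloor(n+1)C\rfloor\sim_\qq K_Y+S+\{(n+1)C\}+(n+1)h^*H.
\]
Regard $s_0=\omega^{-1}$ as a rational section of $L$. Over $\xi_V$, its divisor is $nC-\lfloor(n+1)C\rfloor$. The divisor of $s_0|_W$ is $-\ddiv\omega_W-\lfloor(n+1)\Psi_W\rfloor$. Both are integral with coefficients greater than $-1$. So $s_0$ is regular over a neighborhood of $\xi_V$, and $s_0|_W$ is a nonzero regular section of $L|_W$.

We claim that $s_0|_W$ extends to $Y$. We may assume that $W\neq Y$. Let $\nu\colon Y'\to Y$ be the blow-up of $W$, with $G=\nu^{-1}(W)$, and put $h'=h\circ\nu$. Write $K_{Y'}+S'=\nu^*(K_Y+S)$. Then
\[
\nu^*L-G\sim_\qq K_{Y'}+(S'-G)+\nu^*\{(n+1)C\}+(n+1)h'^*H.
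\]
We apply the Ambro--Fujino theorem \cite[Theorem 6.3]{Fuj11} to this log smooth boundary. Its vanishing part gives $H^1(Z,h'_*\oo(\nu^*L-G))=0$. Its torsion-freeness part says that the support of any nonzero section of $R^1h'_*\oo(\nu^*L-G)$ contains the image of a stratum, and so contains $V$. Hence $H^1(Y',\nu^*L-G)$ injects into the stalk of $R^1h'_*\oo(\nu^*L-G)$ at $\xi_V$. The obstruction to extending the pull-back of $s_0|_W$ from $G$ vanishes in this stalk, because $s_0$ is an extension there. This proves the claim.

Let $s\in H^0(Y,L)$ be an extension, with divisor of zeros $(s)_0$. Define $n\Gamma=(s)_0+nS+\lfloor(n+1)C\rfloor$. Then $n(K_Y+\Gamma)\sim0$, and $\Gamma=S=\Psi$ near $\xi_W$. Finally,
\[
(n+1)\Psi-n\Gamma\leq S+\{(n+1)C\}.
\]
The right-hand side is lc and has the same lc places as $\Psi$. This gives the inequalities.
\end{proof}

\begin{theorem}\label{thm:finite}
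Given $c$, an even integer $q$ and a rational number $\epsilon>0$, there is a positive integer $n$ with the following property. Let $B\leq\Delta$ be in standard position, with $qB$ integral and $\dim W\leq c$. Assume that $\Delta$ is rational and $(1+\epsilon)^2$-extremal. Then $B$ has an $n$-complement $\Gamma$ with $A_\Gamma\leq(1+\epsilon)^2A_\Delta$.
\end{theorem}

\begin{proof}
Let $p=p(c,q)$ be as in Proposition \ref{prop:adj}. Let $n\geq1/\epsilon$ be a common multiple of $p$ and of the integer given by Proposition \ref{prop:fano}.

The stratum $W$ lies in the fiber, so it is projective. Otherwise, take a Cartier divisor through $t$ that does not contain the image of $W$. Adding a large multiple of its pull-back to $\Delta$ would contradict Lemma \ref{lem:rigid}.

\textbf{Step 1:} We construct two ample models.

Put $D=\Delta-B$ and $U=X\setminus\Supp D$. For small $\tau>0$, run an MMP for $K_X+\Delta+\tau D\sim_\qq\tau D$. It ends with a dlt pair $(X_0,B_0)$ and a contraction $g_0\colon X_0\to Z_0$. The transform of $D$ is $g_0^*H_0$, with $H_0$ effective and ample over $T$.

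Next, let $Y\to X$ be a log resolution that is an isomorphism at the generic points of the strata. Put $\Sigma=\Sigma_B$ and $F=\Sigma-\Delta_Y\geq0$. The support of $F$ consists of the exceptional divisors and the strict transform of $\Supp D$. Run an MMP for $K_Y+\Sigma\sim_\qq F$. It ends with a dlt pair $(Y',\Sigma')$ and a contraction $g\colon Y'\to Z$. The transform of $F$ is $g^*H$, with $H$ effective and ample over $T$.

For a prime divisor $E$ over $X$, put
\[
A^-(E)=A_\Delta(E)+\epsilon\ord_Eg^*H.
\]
This is the log discrepancy for the push-forward $B^-_{Y'}=\Delta_{Y'}-\epsilon g^*H$ of $B^-$. The pair $(Y',\Delta_{Y'}+g^*H)$ is lc, and $\ord_Eg^*H\leq\ord_EF$. Hence
\begin{equation}\label{eq:Aminus}
A^-\leq(1+\epsilon)A_\Delta,\qquad A^-(E)\leq1-\mult_EB\ \text{ for $E$ on $X$.}
\end{equation}

The open sets $X_0\setminus\Supp g_0^*H_0$ and $Y'\setminus\Supp g^*H$ are isomorphic to $U$ in codimension one, and at the generic points of the strata of $(X,\Delta)$. So the affine varieties $Z_0\setminus\Supp H_0$ and $Z\setminus\Supp H$ are both equal to $Z^\circ=\Spec\oo(U)$. Let $W_0\subset X_0$ and $W'\subset Y'$ be the transforms of $W$. Their images $V_0$ and $V$ are projective, and they have the same nonempty intersection $V^\circ$ with $Z^\circ$.

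We apply Lemma \ref{lem:center} to $(X_0,B_0)$. It shows that $V_0$ is normal and lies in the center on $Z_0$ of every lc place of $\Delta$. Thus $V$ lies in the center on $Z$ of every such place. For $u<1$ close to one, $(Y',\Delta_{Y'}+ug^*H)$ is a dlt pair with the same lc places as $\Delta$. By the same lemma, $V$ is normal as well.

\textbf{Step 2:} We descend the alternative (S1), (S2) to $V$.

Apply Proposition \ref{prop:adj} to $(X_0,B_0)\to Z_0$ and $W_0$. We obtain $\theta$, $L$ and $(V_0,B_{V_0},\bM)$. Put $\Delta_{V_0}=B_{V_0}+H_0|_{V_0}$. Then
\[
K_{V_0}+\Delta_{V_0}+\bM_{V_0}=(L+H_0)|_{V_0}\sim_\qq0.
\]
Let $a(P)$ be the log discrepancy of $P$ for $(V_0,\Delta_{V_0},\bM)$, and put $a^-(P)=a(P)+\epsilon\ord_P(H|_V)$. The number $d(E)$ does not change when we add a divisor pulled back from a model of $V$. So, for $E\to P$,
\begin{equation}\label{eq:defect}
A_{\Delta_W}(E)=d(E)+m_Ea(P).
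\end{equation}
For each $P$, some $E\to P$ has $d(E)=0$. In particular, $a(P)>0$.

We claim that every prime divisor $P$ on $V$ satisfies one of the following:
\begin{itemize}
\item[(V1)] $a^-(P)\geq(1+\epsilon)a(P)$; or
\item[(V2)] $1-a^-(P)\in\Phi_p$.
\end{itemize}
Choose a prime divisor $E$ on $W'$ that dominates $P$. First, suppose that $E$ lies in a component of $\lfloor\Sigma'\rfloor$ that does not contain $W'$. Then $E$ has coefficient one in $\Sigma'_{W'}$. By \eqref{eq:defect},
\[
0=d(E)+m_E\big(a(P)-\ord_P(H|_V)\big),
\]
which gives (V1). Otherwise, every component of $\Sigma'$ through $E$ is of type (S2) or comes from $\lfloor B\rfloor$. So, near $\xi_E$, the divisor $B^-_{Y'}\leq\Sigma'$ is a dlt boundary with coefficients in $\frac1q\zz$. Its different on $W'$ has coefficient $1-j/(ql)\in\Phi_q$ along $E$. By \eqref{eq:defect},
\[
0<a^-(P)=\frac1{m_E}\Big(\frac j{ql}-d(E)\Big)=\frac{jp/q-lp\,d(E)}{p\,l\,m_E}.
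\]
The numerator is an integer that is at most $p$. This gives (V2).

\textbf{Step 3:} We find $\varphi\in\cc(V)^*\otimes\qq$ with $\ddiv\varphi+\epsilon H|_V\geq0$.

If $V$ is a point, take $\varphi=1$. Otherwise, consider the divisors of type (V2) that are exceptional over $V_0$. They lie in $\Supp H|_V$, so they are finite in number and satisfy $a(P)<a^-(P)\leq1$. Let $V_1\to V_0$ be a $\qq$-factorial model that extracts exactly these divisors \cite[Lemma 4.6]{BZ16}. Let $\Delta_1\geq0$ be the crepant transform of $\Delta_{V_0}$, and put
\[
B_1=\sum_{P\text{ of type (V2)}}(1-a^-(P))P\leq\Delta_1.
\]
Every prime divisor of $V_1$ lying over $V_0\setminus V^\circ=\Supp H_0|_{V_0}$ appears in $\Delta_1-B_1$. Indeed, if it is of type (V2), then $a^-(P)>a(P)$. If it is not, then it is a component of $H_0|_{V_0}\leq\Delta_{V_0}$ and does not appear in $B_1$. Thus $\Delta_1-B_1$ is big.

Proposition \ref{prop:fano} now gives $\Theta_1=\Delta_1+\ddiv\varphi\geq B_1$, with log discrepancies at most $(1+\epsilon)a$. For a prime divisor $P$ on $V$ of either type, we get $a(P)-\ord_P\varphi\leq a^-(P)$. This says that $\ddiv\varphi+\epsilon H|_V\geq0$.

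\textbf{Step 4:} We extend $\varphi$ to a $\qq$-complement.

The subvariety $V$ is normal and $H$ is ample. By Serre vanishing, $\varphi$ extends to $\tilde\varphi\in\oo_{Z,\xi_V}^*\otimes\qq$ with $\ddiv\tilde\varphi+\epsilon H\geq0$. Put $\Theta=\Delta+\ddiv\tilde\varphi$ on $X$. Then $A_\Theta\leq A^-$, and $\Theta=\Delta$ near $\xi_W$. By \eqref{eq:Aminus} and Lemma \ref{lem:rigid}, after shrinking $T$, the pair $(X,\Theta)$ is lc and $(W,\Theta_W)$ is klt.

By \eqref{eq:defect}, the generalized pair $(V_1,\Theta_1,\bM)$ is then klt. So case (2) of Proposition \ref{prop:fano} holds. That is,
\[
n\big((L+H_0)|_{V_0}+\ddiv\varphi\big)=\ddiv\chi
\]
for some $\chi\in\cc(V)^*$. If $V$ is a point, we take $\chi=1$. Lift $\chi$ to a unit $\tilde\chi$ of $\oo_{Z,\xi_V}$, and put $\omega=\theta^{n/p}/\tilde\chi$. Then $\ddiv\omega_W=-n\Theta_W$. Also, $\ddiv\omega=-n\Delta_{Y'}$ over a neighborhood of $\xi_V$, because $Y'$ and $X_0$ are isomorphic in codimension one over $Z^\circ$.

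\textbf{Step 5:} We lift in degree $n$.

For rational $u\in(0,1)$, put $\Psi=(1-u)B^-_{Y'}+u\Theta_{Y'}$. Then
\[
-(K_{Y'}+\Psi)\sim_\qq\epsilon(1-u)g^*H,\qquad(1-u)A_\Delta\leq A_\Psi\leq A^-.
\]
So $\Psi$ is sub-lc with the same lc places as $\Delta$. It equals $\Delta_{Y'}$ over a neighborhood of $\xi_V$. Pass to a log resolution that is independent of $u$ and is an isomorphism at $\xi_{W'}$. As $u\to1$, the divisor $(n+1)\Psi_W+\ddiv\omega_W$ tends to $\Theta_W$, whose coefficients are less than one. Thus Lemma \ref{lem:lift} applies for $u$ close to one. Let $\Gamma$ be the trace on $X$ of the resulting divisor. By \eqref{eq:Aminus},
\[
A_\Gamma\leq(1+1/n)(1+\epsilon)A_\Delta\leq(1+\epsilon)^2A_\Delta.
\]
Let $E$ be a prime divisor on $X$ with coefficient $b$ in $B$. If $b=1$, then $A_\Gamma(E)\leq0$. If $b<1$, then $nA_\Gamma(E)<(n+1)(1-b)$, and integrality gives $A_\Gamma(E)\leq1-b$. Hence $\Gamma\geq B$. Finally, $\Gamma=\Delta$ near $\xi_W$, so $(X,\Gamma)$ is lc near the fiber by Lemma \ref{lem:rigid}.
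\end{proof}

\section{DCC coefficients}\label{sec:dcc}

In this section, we round the coefficients of $B$ up to a finite set. The idea of raising them one at a time comes from \cite{FM20,FMX}. Here the bound must not depend on the dimension, and we must keep \eqref{eq:main}.

\begin{lemma}\label{lem:acc}
Fix $c$ and a DCC set $\Lambda'\subset[0,1]$. Let $(X,C)$ be a $\qq$-factorial dlt pair with coefficients in $\Lambda'$, and let $g\colon X\to Z$ be a contraction with $K_X+C\sim_{\rr,Z}0$. Let $W$ be a stratum of dimension at most $c$, and let $P$ be a component of $C$ with $g(W)\subset g(P)$. Then $b=\mult_PC$ lies in a finite set depending only on $c$ and $\Lambda'$.
\end{lemma}

\begin{proof}
If $Z$ is a point, this is the global ACC for pairs of bounded coregularity, proved in \cite{FMP22}. So assume that $\dim Z>0$, that $b<1$, and that $1\in\Lambda'$. Adding pull-backs of general hyperplane sections, we may assume that $g(W)$ is a closed point $z$. Passing to another dlt model, we may assume that a component $E$ of $\lfloor C\rfloor$ lies over $z$.

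For small $\tau>0$, run an MMP for $K_X+C-\tau E$ over $Z$. It is crepant for $C$, and it does not lower the log discrepancies of $C-\tau E$. So it does not contract $E$. At the end, $-E$ is nef over $Z$, so $E$ is the whole fiber over $z$. If $P$ has been contracted, we extract it again, and nothing else \cite[Corollary 1.4.3]{BCHM}. In either case, the fiber is connected, lies in $E\cup P$, and meets $P$. So $P$ meets $E$.

Adjunction to the normalization of $E$ gives a projective lc Calabi--Yau pair. By Lemma \ref{lem:source}, its coregularity is at most $c$. Its coefficients lie in a fixed DCC set. One of them is $(m-1+f+kb)/m$, where $m,k\geq1$ and $f$ is a sum of elements of $\Lambda'$. By the projective case, this number lies in a finite set. Then so does $b$, by \cite[Lemma 5.2]{HMX14}.
\end{proof}

We say that a divisor \emph{moves off} $W$ if it is $\rr$-linearly equivalent to an effective divisor whose support does not contain $W$.

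\begin{lemma}\label{lem:threshold}
Let $(Y,\Sigma)$ be a $\qq$-factorial dlt pair, projective over an affine variety. Let $W$ be a stratum, let $P\not\supset W$ be a prime divisor, and let $0<x_1\leq\mult_P\Sigma$. Suppose that $K_Y+\Sigma$ moves off $W$, but $K_Y+\Sigma-x_1P$ does not. Then, for some $x\in[0,x_1)$, the divisor $K_Y+\Sigma-xP$ moves off $W$ and has an MMP $Y\dashrightarrow Y'$ with the following properties. The MMP is an isomorphism at $\xi_W$ and $\xi_P$, and the contraction $g\colon Y'\to Z$ to the ample model satisfies $g(W')\subset g(P')$.
\end{lemma}

\begin{proof}
Put $D_y=K_Y+\Sigma-yP$. Let $x$ be the supremum of those $y\in[0,x_1]$ for which $D_y$ moves off $W$. Then $D_x$ is pseudo-effective, and we run an MMP to a good minimal model $Y'$. Its finitely many steps are $D_y$-negative for all $y$ near $x$. Some such $D_y$ moves off $W$, so the MMP is an isomorphism at $\xi_W$. Hence, for $y$ near $x$, the divisor $D_y$ moves off $W$ as soon as its transform $D'_y$ moves off $W'$. In particular, $D_x$ moves off $W$, and $x<x_1$.

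Suppose that $P'=0$ or $g(W')\not\subset g(P')$. Choose an effective Cartier divisor $H$ on $Z$ that does not contain $g(W')$ and satisfies $g^*H\geq P'$. For small $\tau>0$, the divisor
\[
D'_{x+\tau}=(D'_x-\tau g^*H)+\tau(g^*H-P')
\]
moves off $W'$. This contradicts the choice of $x$.
\end{proof}

\begin{notation}
Fix a rational number $\epsilon>0$ and a closed DCC set $\Lambda\subset\qq\cap[0,1]$ containing $0$ and $1$. Let $\Lambda_0\subset\Lambda$ be a finite subset containing $0$ and $1$. For $b\in\Lambda$, put
\[
\overline b=\min\{x\in\Lambda_0\mid x\geq b\},\qquad\underline b=b-(\overline b-b)/\epsilon.
\]
For a divisor $B$ with coefficients in $\Lambda$, we define $\overline B$ and $\underline B$ coefficient by coefficient.
\end{notation}

\begin{lemma}\label{lem:round}
Given $c$, the set $\Lambda_0$ can be chosen so that the following hold. First, $\underline b>0$ for all nonzero $b\in\Lambda$. Second, if $B$ has coefficients in $\Lambda$ and $\underline B$ has an $\rr$-complement of coregularity at most $c$, then $\overline B$ has an $\rr$-complement.
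\end{lemma}

\begin{proof}
Write $\Lambda$ as an increasing union of finite sets $\Lambda_i$, for $i\geq1$, each containing $0$ and $1$. We use the following observation.
\begin{itemize}
\item[$(*)$] Let $b_k\in\Lambda$ be rounded with respect to $\Lambda_{i_k}$, where $i_k\to\infty$. Along a subsequence, $b_k$ is non-decreasing, with limit $b_\infty\in\Lambda$. Eventually $b_\infty\in\Lambda_{i_k}$. So the intervals $[\underline{b_k},\overline{b_k}]$ lie weakly below $b_\infty$ and converge to it.
\end{itemize}
This shows that the first property holds for large $i$. Suppose that the second fails for all large $i$, and fix a counterexample $B$ for one such $i$.

Choose an $\rr$-complement $\Delta$ of $\underline B$ with least coregularity. We may assume that $\underline B\leq\Delta$ is in standard position. Let $\underline B\leq C\leq\overline B$. By Lemma \ref{lem:rigid}, $C$ has an $\rr$-complement whenever $\Delta-C$ moves off $W$. Thus $\Delta-\overline B$ does not move off $W$, whereas $\Delta-\underline B$ does. For small $\tau>0$, all the pairs $(X,\Delta+\tau(\Delta-C))$ are dlt, with log canonical class $\tau(\Delta-C)$.

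We raise the coefficients from $\underline B$ to $\overline B$ one at a time, and apply Lemma \ref{lem:threshold} at the first failure. We obtain a boundary $C$ that has an $\rr$-complement, and a component $P$ whose coefficient $x_i$ lies in $[\underline{b_i},\overline{b_i})$ for some $b_i\in\Lambda$. The other coefficients of $C$ have the form $\underline b$ or $\overline b$. We also obtain $g\colon X'\to Z$ with $K_{X'}+C'\sim_{\rr,Z}0$ and $g(W')\subset g(P')$. The pair $(X',C')$ is lc near the fiber, since it has an $\rr$-complement.

Let $\Lambda'$ consist of $\Lambda$, the numbers $x_i$, and the numbers $\underline b$ for all $b\in\Lambda$ and all large $i$. For fixed $i$, the numbers $\underline b$ form a DCC set. With $(*)$, it follows that $\Lambda'$ is a DCC set. We apply Lemma \ref{lem:acc} to dlt modifications of the pairs $(X',C')$. It shows that the $x_i$ lie in a finite set. But by $(*)$, a subsequence of the $x_i$ converges to a limit that is strictly larger than its terms. This is a contradiction.
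\end{proof}

\begin{proposition}\label{prop:round}
Let $\Lambda_0$ be as in Lemma \ref{lem:round}. Let $B\leq\Delta$ be in standard position, with $\dim W\leq c$ and the coefficients of $B$ in $\Lambda$. Assume that $\Delta$ is $(1+\epsilon)$-extremal. Then $\overline B$ has an $\rr$-complement $\Theta$ with $A_\Theta\leq(1+\epsilon)A_\Delta$.
\end{proposition}

\begin{proof}
Let $Y\to X$ be a log resolution that is an isomorphism at $\xi_W$. Form $\Sigma_{\overline B}\leq\Sigma_B$ as in \S\ref{sec:aux}. Let $\Xi$ have coefficient $1$ along the divisors of type (S1) for $\overline B$, and the same coefficient $b$ as $B$ along the others. Since $\delta+(\delta-\overline b)/\epsilon\geq\underline b$ whenever $\delta\geq b$, we have
\[
0\leq\underline\Xi\leq\Sigma_{\overline B},\qquad(\overline B)^-\leq\overline\Xi.
\]
If $K_Y+\Sigma_{\overline B}$ moves off $W$, we conclude by \eqref{eq:member} and Lemma \ref{lem:rigid}. Suppose that it does not.

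The divisor $K_Y+\Sigma_B\sim_\rr\Sigma_B-\Delta_Y$ moves off $W$. We lower the coefficients from $\Sigma_B$ to $\Sigma_{\overline B}$ one at a time and apply Lemma \ref{lem:threshold}. We obtain a boundary $\Sigma$ between the two, a component $P$ of $\Sigma-\Sigma_{\overline B}$, and a good minimal model $g\colon Y'\to Z$ of $(Y,\Sigma)$ with $g(W')\subset g(P')$.

Put $\Psi=(1+\epsilon)\Delta_Y-\epsilon\Sigma$. Then $\Psi\leq(\overline B)^-\leq\overline\Xi$, and the first inequality is strict along $P$. Moreover, $K_{Y'}+\Psi'\sim_{\rr,Z}0$. Pick a closed point $z\in g(W')$. Over $z$, the boundary $\Sigma'$ is an $\rr$-complement of the transform of $\underline\Xi$, and its coregularity is at most $c$. By Lemma \ref{lem:round}, the transform of $\overline\Xi$ has an $\rr$-complement $\Omega$ over $z$.

Over a neighborhood of $z$, the divisor $\Omega-\Psi'$ is effective and is a pull-back from $Z$. It contains $P'$, hence also $W'$. But $\Psi'=\Delta_{Y'}$ near $\xi_{W'}$, so $W'$ is an lc center of $\Psi'$. Therefore $(Y',\Omega)$ is not lc, a contradiction.
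\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
We replace $\Lambda$ by the closure of $\Lambda\cup\{0,1\}$, which is again a rational DCC set. Choose a rational number $\epsilon_1>0$ such that $\lambda=1+\epsilon_1$ satisfies $\lambda^{6c+6}\leq1+\epsilon$. Let $\Lambda_0$ be given by Lemma \ref{lem:round} for $c$, $\Lambda$ and $\epsilon_1$. Let $q$ be an even common denominator of $\Lambda_0$, and let $n$ be given by Theorem \ref{thm:finite} for $c$, $q$ and $\epsilon_1$.

By Lemma \ref{lem:extremal}, there is a $\lambda$-extremal complement of $B$ with log discrepancies at most $\lambda^{2c+1}A_\Delta$. We pass to standard position, apply Proposition \ref{prop:round}, and push forward. This gives an $\rr$-complement $\Theta$ of $\overline B$ on $X$ with $A_\Theta\leq\lambda^{2c+2}A_\Delta$.

By Lemma \ref{lem:extremal} again, there is a $\lambda^2$-extremal $\qq$-complement of $\overline B$ with log discrepancies at most $\lambda^{6c+4}A_\Delta$. All these complements have coregularity at most $c$. We pass to standard position, apply Theorem \ref{thm:finite}, and push forward. We obtain an $n$-complement $\Gamma\geq\overline B\geq B$ with $A_\Gamma\leq\lambda^{6c+6}A_\Delta$.
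\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:JM}]
Let $v$ compute $\mu=\lct(X,B;\mathfrak a_\bullet)$, so that $0<A_B(v)=\mu\,v(\mathfrak a_\bullet)<\infty$. Let $\xi$ be the center of $v$, and let $x$ be a closed point of its closure. Put $\mu_m=\lct(X,B;\mathfrak a_m)$. Then $m\mu_m\to\mu$ along sufficiently divisible $m$ \cite{JM12}.

On an affine neighborhood of $x$, take $k>\mu_m$ general divisors $D_1,\dots,D_k$ defined by elements of $\mathfrak a_m$. Then $\Delta_m=B+\frac{\mu_m}k\sum D_i$ is lc, and
\[
A_{\Delta_m}(v)\leq A_B(v)-\mu_mv(\mathfrak a_m)\leq(\mu-m\mu_m)\,v(\mathfrak a_\bullet)\longrightarrow0.
\]
We apply Theorem \ref{main} to the identity of this neighborhood, with $c=\dim X$ and $\epsilon=1$. For a fixed $n$, we obtain $n$-complements $\Gamma_m$ of $B$ near $x$ with $A_{\Gamma_m}\leq2A_{\Delta_m}$ on divisors. This inequality says that $2\Delta_m-\Gamma_m$ is sub-lc, so it also holds for $v$. Hence $A_{\Gamma_m}(v)\to0$.

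Replacing $n$ by a multiple, we may assume that $n(K_X+B)$ is Cartier at $x$. Then $n(\Gamma_m-B)=\ddiv f_m$ for some $f_m\in\oo_{X,x}$, and
\[
v(f_m)=nA_B(v)-nA_{\Gamma_m}(v)\longrightarrow nA_B(v).
\]
The valuation ideals of $v$ in $\oo_{X,\xi}$ have finite colength. So $v$ takes only finitely many values below any given bound on this ring. Hence $A_{\Gamma_m}(v)=0$ for some $m$. A valuation of log discrepancy zero for an lc pair is monomial on a log resolution \cite[Corollary 5.4]{JM12}. Thus $v$ is quasi-monomial.
\end{proof}

\begin{thebibliography}{CHHX25}

\bibitem[Amb03]{Amb03} F. Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003).

\bibitem[Amb04]{Amb04} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004).

\bibitem[Bir12]{Bir12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012).

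\bibitem[Bir19]{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[Bir21]{Bir21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[Bir23]{Bir23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BZ16]{BZ16} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[CHHX25]{CHHX25} G. Chen, J. Han, Y. He, and L. Xie, \emph{Boundedness of complements for generalized pairs}, Proc. Lond. Math. Soc. \textbf{130} (2025).

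\bibitem[CHX24]{CHX24} G. Chen, J. Han, and Q. Xue, \emph{Boundedness of complements for log Calabi--Yau threefolds}, Peking Math. J. \textbf{7} (2024).

\bibitem[FFMP25]{FFMP25} F. Figueroa, S. Filipazzi, J. Moraga, and J. Peng, \emph{Complements and coregularity of Fano varieties}, Forum Math. Sigma \textbf{13} (2025).

\bibitem[FMP22]{FMP22} F. Figueroa, J. Moraga, and J. Peng, \emph{Log canonical thresholds and coregularity}, arXiv:2204.05408.

\bibitem[FMM25]{FMM25} S. Filipazzi, M. Mauri, and J. Moraga, \emph{Index of coregularity zero log Calabi--Yau pairs}, Algebra Number Theory \textbf{19} (2025).

\bibitem[FM20]{FM20} S. Filipazzi and J. Moraga, \emph{Strong $(\delta,n)$-complements for semi-stable morphisms}, Doc. Math. \textbf{25} (2020).

\bibitem[FMX19]{FMX} S. Filipazzi, J. Moraga, and Y. Xu, \emph{Log canonical $3$-fold complements}, arXiv:1909.10098.

\bibitem[Fuj11]{Fuj11} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011).

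\bibitem[Fuj17]{Fuj17} O. Fujino, \emph{Foundations of the minimal model program}, MSJ Memoirs 35, 2017.

\bibitem[HMX14]{HMX14} C. D. Hacon, J. McKernan, and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014).

\bibitem[HLS19]{HLS19} J. Han, J. Liu, and V. V. Shokurov, \emph{ACC for minimal log discrepancies of exceptional singularities}, preprint, 2019.

\bibitem[HJL26]{HJL26} Z. Hu, Y. Ji, and K. Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem[HLS26]{HLS26} Z. Hu, K. Liu, and Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics 200, 2013.

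\bibitem[Kol16]{Kol16} J. Koll\'ar, \emph{Sources of log canonical centers}, Adv. Stud. Pure Math. \textbf{70} (2016), 29--48.

\bibitem[OAI26a]{OAIa} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[OAI26b]{OAIb} OpenAI, \emph{Uniform indices for semi-log-canonical log Calabi--Yau pairs}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[OAI26c]{OAIc} OpenAI, \emph{Bounded klt complements for Fano contractions}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Sho00]{Sho00} V. V. Shokurov, \emph{Complements on surfaces}, J. Math. Sci. (New York) \textbf{102} (2000).

\bibitem[Sho20]{Sho20} V. V. Shokurov, \emph{Existence and boundedness of $n$-complements}, arXiv:2012.06495.

\bibitem[Xu20]{Xu20} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\end{thebibliography}

\end{document}
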